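# A non-computable elliptic locus for tuples of matrices in SL(2,ℝ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for large $N$ the set of $N$-tuples in $\mathrm{SL}(2,\mathbb R)$ with no elliptic product is not Turing computable, and neither is its boundary. We also show that semidiscreteness of finitely generated subsemigroups of $\mathrm{SL}(2,\mathbb Q)$ is undecidable, and that such a semigroup can have a non-computable limit set.

## 1. Introduction

An $N$-tuple of matrices in $\mathrm{SL}(2,\mathbb R)$ is *uniformly hyperbolic* if the norms of its products grow exponentially with their length, at a uniform rate. It is *elliptic* if some product has trace in $(-2,2)$. These conditions define disjoint open sets $\mathcal H_N,\mathcal E_N\subset \mathrm{SL}(2,\mathbb R)^N$, introduced by Yoccoz [Yo] and studied by Avila, Bochi and Yoccoz [ABY]. By a theorem of Avila [Yo, Proposition 6], the closure of $\mathcal E_N$ is the complement of $\mathcal H_N$. So the bifurcation locus $\partial\mathcal E_N$ consists exactly of the tuples which are neither hyperbolic nor elliptic. It is described in [ABY] for $N=2$, and its description for more matrices has remained open.

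Can this locus at least be drawn by a computer? Penrose [Pe] asked this about the Mandelbrot set, and Hertling [He] showed that density of hyperbolicity implies a positive answer. The counterpart of density of hyperbolicity here is Yoccoz's question whether $\overline{\mathcal H_N}=\mathcal E_N^c$. Membership in $\mathcal H_N$ and in $\mathcal E_N$ can be certified in finite time, so this equality makes $\mathcal E_N^c$ computable. It holds for $N=2$ [ABY]. Jacques and Short [JS] disproved it for $N\ge3$, and Christodoulou [Ch] disproved their amended version. Their examples leave room for some other effective description of $\mathcal E_N^c$.

Coronel, Rojas and Yampolsky [CRY] showed that a bifurcation locus can be non-computable. They work in the cubic family $\lambda z+bz^2+z^3$, and transfer to the parameter plane a non-computable Julia set of Braverman and Yampolsky [BY]. Their example depends on a specially constructed multiplier $\lambda$. The definition of $\mathcal E_N$ contains no constant to be constructed, and yet the same phenomenon occurs.

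**Main Theorem.** *There is $N_0$ such that for every $N\ge N_0$, neither $\partial\mathcal E_N$ nor $\mathcal E_N^c$ is computable. More precisely, there is a rational tuple in no neighbourhood of which either set is lower computable.*

In particular, Yoccoz's question cannot be repaired by adding to $\mathcal H_N$ any family of exceptional tuples that an algorithm can list. The construction also gives the following; the terms are recalled in §3.1.

**Theorem 1.1.** *There are $B_1,\dots,B_{N_0-1}\in \mathrm{SL}(2,\mathbb Q)$ with the following properties.*

*(a) Given $H\in \mathrm{SL}(2,\mathbb Q)$, it is undecidable whether the semigroup generated by the $B_i$ and $H$ contains an elliptic element. It is also undecidable whether it is semidiscrete, and whether it is semidiscrete and inverse free.*

*(b) The backward limit set, or Julia set, of the semigroup generated by the $B_i$ is not computable.*

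Jacques and Short ask for a classification of the finite sets of Möbius maps that generate semidiscrete inverse free semigroups, and give an algorithm for two generators [JS, Problem 1.1 and Theorem 1.2]. Part (a) rules out an algorithm in general. For finitely generated *groups* with algebraic entries, discreteness is decidable [Ma].

The closest undecidability result is that of Quartz, Shevchenko, De Sterck and Liu [QSDL] on mortality of $2\times2$ integer matrices. They too use digit-deleting maps, maps of the form $z/(1+hz)$, and a change of coordinates for each control state. They detect errors $p$-adically, which gives no information about nearby real matrices. Earlier, Dube [Du] obtained undecidability results for affine iterated function systems.

Our proof has two main steps. We first simulate a Turing machine by Möbius maps so that all incorrect computations stay away from prescribed real intervals (§4.1). We then add generators which make the simulation rigid: a small perturbation either amounts to a change of coordinates or creates an elliptic product (§4.2). This step uses heteroclinic connections, as in [ABY], and a projective construction in the manner of von Staudt. As in [CRY], a non-computable dynamical set is then read off in parameter space. We do not estimate $N_0$, and we do not decide whether $\partial\mathcal H_N$ is computable.

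## 2. Preliminaries on Computability

### 2.1. Computable closed sets

We follow [We, BY]. An open subset of $\mathbb R^\ell$ is *recursively enumerable* (r.e.) if it is the union of a computable sequence of rational balls. A closed set $K$ is *upper computable* if its complement is r.e. It is *lower computable* if an algorithm lists the rational open balls which meet $K$. It is *lower computable in* a rational ball $U$ if this can be done for the balls contained in $U$.

A closed set is *computable* if it is both upper and lower computable. This means that each bounded part of it can be drawn at any resolution. We regard $\mathrm{SL}(2,\mathbb R)^N$ as a subset of $\mathbb R^{4N}$, and $\widehat{\mathbb R}=\mathbb R\cup\{\infty\}$ as a circle in the plane. The next lemma follows from the definitions and, for (b), compactness.

**Lemma 2.1.** *(a) If $K$ is lower computable in $U$ and the open sets $O_e$ are uniformly r.e., then $\{e:O_e\cap U\cap K\neq\emptyset\}$ is r.e.*

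*(b) If $K\subset\widehat{\mathbb R}$ is upper computable and $J_e$ is a computable sequence of closed arcs with rational endpoints, then $\{e:J_e\cap K=\emptyset\}$ is r.e.*

### 2.2. A lemma on computation histories

Fix a Turing machine for which the set $\mathsf{Halt}$ of those $e\geq0$ such that it halts on input $1^e$ is not recursive. The complement of $\mathsf{Halt}$ is then not r.e. We arrange that the initial state $q_0$ is not halting, and that the tape is infinite to the left. On the right it ends in a marker $\#$, which is never erased, passed or written elsewhere.

A *configuration of width $r$* is a word of length $r$ listing the last $r-1$ cells, with the state inserted before the scanned cell. All other cells must be blank. The initial configurations consist of blanks followed by
$$c_e=q_0\,1^e\,\#.$$
A *history of width $r$* is a concatenation $\Gamma_j\cdots\Gamma_1\Gamma_0$ of such configurations, where $\Gamma_0$ is initial, $\Gamma_{i+1}$ is the successor of $\Gamma_i$, and $\Gamma_j$ is halting. Thus $e\in\mathsf{Halt}$ if and only if some history ends with $c_e$. Let $\Sigma$ be the alphabet of the histories, and let $0$ be an additional symbol. The following is standard.

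**Lemma 2.2 (Checking with a delay).** *There is a finite automaton $\mathcal A$ with the following property. Let $r\ge1$ and $a_1,\dots, a_L\in\Sigma$, and put $a_i=0$ for $i\le0$. Then $\mathcal A$ accepts the sequence of pairs $(a_i,a_{i-r})_{1\le i\le L}$ if and only if $a_1\cdots a_L$ is a history of width $r$.*

*Proof.* The automaton checks that the first $\#$ occurs at the last position whose second component is $0$. It checks that afterwards the two components show $\#$ simultaneously, and that the word ends with $\#$ and contains at least two of them. This says that the word is cut into rows of length $r$, each row after the first being read together with the preceding one. The remaining conditions concern single rows or adjacent rows. They are regular, since a step of the machine changes at most three adjacent letters. ∎

## 3. Preliminaries on dynamics of Möbius semigroups

### 3.1. Semigroups and limit sets

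Signs of matrices play no role, so we work in $G=\mathrm{PSL}(2,\mathbb R)$, acting on $\widehat{\mathbb R}$. An element is *rational* if it comes from $\mathrm{SL}(2,\mathbb Q)$. Rational elements are dense in $G$.

A semigroup $S\subset G$ is *semidiscrete* if it does not accumulate at the identity, and *inverse free* if it does not contain the identity. Its *backward limit set* $\Lambda^-(S)$ is the set of accumulation points in $\widehat{\mathbb R}$ of $\{F^{-1}(\sqrt{-1}):F\in S\}$. This set contains the repelling fixed points of the hyperbolic elements of $S$, and is invariant under $F^{-1}$ for $F\in S$; see [FMS, JS].

**Lemma 3.1 (Ping-pong).** *Let $\Theta,\Omega\subset\widehat{\mathbb R}$ be disjoint non-empty open sets, and suppose that every generator of $S$ maps $\Theta\cup\Omega$ into $\Omega$. Then $S$ is semidiscrete and inverse free, has no elliptic element, and $\Lambda^-(S)\cap\Omega=\emptyset$.*

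*Proof.* Every element moves $\Theta$ off itself, so the identity is not in $\overline S$. This also excludes elliptic elements, whose powers come arbitrarily close to the identity. Suppose that $F_n^{-1}(\sqrt{-1})\to x\in\Omega$. A subsequence of $F_n^{-1}$ converges to $x$ outside one point of the circle. Then $F_n(\Omega)$ meets $\Theta$ for some $n$, which is impossible. ∎

### 3.2. Diagrams, windows and traps

A *diagram* is a directed graph with finitely many vertices in which each edge $\alpha$ has a label $A_\alpha\in G$. It may have infinitely many edges. It is *rational* if all labels are. The label $A_\gamma$ of a path $\gamma$ is the composition of the labels of its edges, the first edge acting first. Empty paths have the identity as label.

*Windows* are non-empty open sets $W_v\subset\widehat{\mathbb R}$, one for each vertex. We use three notions.

- The windows are *wandering* if $A_\gamma(W_u)\cap W_v=\emptyset$ for every non-empty path $\gamma:u\to v$.
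- An edge $\alpha:v\to w$ is *isolated* if $A_\alpha(W_v)\cap A_\gamma(W_u)=\emptyset$ for every other path $\gamma:u\to w$, including the empty one.
- A *trap* from $u$ to $v$ is a non-empty compact set $\mathcal K\subset G$ such that $F(W_u)\cap W_v\ne\emptyset$ for all $F\in\mathcal K$. A labelling of the graph *falls into* the trap if some path from $u$ to $v$ has its label in $\mathcal K$.

The condition on $F$ is open, so every trap has a compact neighbourhood which is again a trap. Perturbed labels will be written $\tilde A_\alpha$.

### 3.3. From diagrams to semigroups

**Lemma 3.2 (Closing a diagram).** *Let $\mathcal D$ be a rational diagram with wandering windows and finitely many traps. Suppose that no vertex is both the start of a trap and the end of a trap. One can add finitely many rational edges, called returns, and choose rational maps $C_v$, so that the following hold for the maps*
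$$B_\alpha=C_wA_\alpha C_v^{-1}\qquad(\alpha:v\to w\text{ an edge of }\mathcal D\text{ or a return}).$$

*(a) They satisfy the hypothesis of Lemma 3.1, and $\Omega\supset C_vA_\gamma(W_u)$ for every non-empty path $\gamma:u\to v$ in $\mathcal D$.*

*(b) For every sufficiently small perturbation of the returns, every trap $\mathcal K$ from $u$ to $v$, and every $F\in\mathcal K$, some return $\alpha:v\to u$ satisfies $1<|\operatorname{tr}\tilde A_\alpha F|<2$.*

*(c) If a trap ends at $v$, then $C_v(W_v)$ contains the repelling fixed point of $B_\alpha$ for some return $\alpha$.*

*Proof.* Fix a point $p_v\in W_v$ for every vertex. Let $F$ belong to a trap from $u$ to $v$. Choose an open interval $I$ such that $\overline I\subset W_u\setminus\{p_u\}$ and $I'=F(I)$ has closure in $W_v\setminus\{p_v\}$. An elliptic map $\rho$ of trace $3/2$, with fixed point close enough to a given point of $I$, sends $\widehat{\mathbb R}\setminus I$ into $I$. Hence a rational map $A$ close to $\rho F^{-1}$ satisfies
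$$A(\widehat{\mathbb R}\setminus I')\subset I,\qquad 1<|\operatorname{tr}AF|<2 .$$
The trace condition is open in $(A,F)$. By compactness, finitely many such maps $A$, used as labels of returns $v\to u$, give (b).

Let $\Theta_v\subset W_v$ be an open interval around $p_v$ missing the finitely many intervals $I$ and $I'$ at $v$. Let $\Omega_v$ be the union of the intervals $I$ at $v$ and of all sets $A_\gamma(W_u)$, where $\gamma:u\to v$ is a non-empty path in $\mathcal D$. The windows are wandering, and the intervals $I$ and $I'$ lie at different vertices. So $\Omega_v$ misses $\Theta_v$ and all the intervals $I'$ at $v$. It follows that every edge $v\to w$, old or new, maps $\Theta_v\cup\Omega_v$ into $\Omega_w$.

Choose disjoint closed arcs $\Delta_v$, an open arc $\Theta$ missing all of them, and rational maps $C_v$ with $C_v(\widehat{\mathbb R}\setminus\Theta_v)\subset\Delta_v$. Put $\Omega=\bigcup_v C_v(\Omega_v)$. A point of $\Theta\cup\Omega$ lies either in $C_v(\Omega_v)$ or outside $\Delta_v$. Therefore $C_v^{-1}(\Theta\cup\Omega)\subset\Theta_v\cup\Omega_v$ for every $v$, and (a) follows.

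Finally, for a return $\alpha:v\to u$, the map $B_\alpha$ sends the complement of $C_v(I')\subset\Delta_v$ into $C_u(I)\subset\Delta_u$. So it is hyperbolic, with repelling fixed point in $C_v(I')$. ∎

## 4. Proof of the Main Theorem

### 4.1. A machine made of Möbius maps

Choose $M\ge15$ large enough to identify $\Sigma$ with a set of multiples of $3$ in $[M,2M]$. A *block* is a triple of integers, and $\mathbf 0=(0,0,0)$. We read a word of blocks also as a word of integers, and lengths count integers. The *source blocks* are
$$(\sigma+\nu_1,\nu_2,\nu_3),\qquad \sigma\in\Sigma\cup\{0\},\quad \nu_i\in\{-1,0,1\}.$$
We call $\sigma$ the *letter* of the block. Let $\hat c_e$ be obtained from $c_e$ by replacing each letter $\sigma$ with $(\sigma,0,0)$.

Let $\mathcal L$ be the regular language of the words
$$\mathbf 0^i\,(1,0,0)\,\mathbf 0^j\,(a_1,2b_1,b_1')\cdots(a_L,2b_L,b_L'),\qquad i,j\ge0,$$
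where $a_l\in\Sigma$, $b_l,b_l'\in\Sigma\cup\{0\}$, and $\mathcal A$ accepts $(a_l,b_l)_{l\le L}$. Their entries lie in $[0,4M]$. Fix a deterministic automaton for $\mathcal L$ which reads one block per transition. Number its states $1,\dots,Q$. We arrange that every state lies on an accepting path, and that no transition enters the initial state $1$.

Let $\beta$ be a large integer and $t=\beta^{-2}$. Constants, including those in $O(\cdot)$, will not depend on $\beta$ or on the words considered. For a word of integers $x=x_1\cdots x_n$, put
$$P_x(z)=x_1t+\dots+x_nt^n+t^nz,\qquad\text{and let}\quad g(z)=\frac z{1-z}.$$
These maps are rational, and $P_{xx'}=P_xP_{x'}$. The derivative of $g$ at $t^k/(1+t^k)$ is $(1+t^k)^2$. So near this point, $g$ adds to a string of digits its copies delayed by $k$ and $2k$ places. This will supply the delay in Lemma 2.2.

The diagram $\mathcal D_0$ consists of:

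- a vertex $s$, with a loop labelled $P_b$ for each source block $b$;
- the states $1,\dots,Q$, with an edge labelled $P_b^{-1}$ for each transition reading $b$;
- an edge $s\to1$ labelled $P_{\mathbf 0}^{-1}gP_{\mathbf 0}$.

For every $e$, define $h_e(z)=P_{\hat c_e}(0)+t^3z$. The diagram $\mathcal D$ is obtained by adding:

- a vertex $\mathrm{out}$, with an identity edge to it from each accepting state;
- a vertex $\mathrm{in}$, with a loop labelled $P_{\mathbf 0}$;
- an edge $\mathrm{in}\to s$ labelled $h_e$ for each $e\notin\mathsf{Halt}$.

This infinite diagram serves only to treat all non-halting inputs at once. Note that
$$h_eP_{\mathbf 0}^{\,j}(z)=P_x(z+O(t)),\tag{4.1}$$
where $x$ consists of the first $j+1$ blocks of $\hat c_e\mathbf 0\mathbf 0\cdots$. If $j+1=|c_e|$, the left side is exactly $P_{\hat c_e}(z)$.

The windows are
$$W_{\rm in}=(2\beta,4\beta),\qquad W_{\rm out}=(3\beta-1,3\beta+1),$$
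and the intervals $W_s$ and $W_q$ of radius $t^4$ centred at $\beta$ and $-\beta-q$. The set
$$\mathcal K_0=\{F\in G:\ |F(z)-z|\le1\text{ for all }z\in[0,5\beta]\}$$
is compact, and is a trap from $\mathrm{in}$ to $\mathrm{out}$.

**Proposition 4.1 (Simulation).** *If $\beta$ is large enough, then:*

*(a) the windows of $\mathcal D$ are wandering, and every edge of $\mathcal D_0$ is isolated in $\mathcal D$;*

*(b) for each $e\in\mathsf{Halt}$ there is a path $\gamma_e$ in $\mathcal D_0$, from $s$ to an accepting state, with $A_{\gamma_e}P_{\hat c_e}\in\mathcal K_0$.*

We need three lemmas. In each, $x=x_1\cdots x_n$ is a word of source blocks beginning with $\mathbf 0$. We put $x_p=0$ for $p>n$ and define the formal series
$$X=\sum_p x_pT^p,\qquad Y=\frac X{1-X}=\sum_{p\ge1}y_pT^p .$$
Suppose that $m\ge1$ and $X=\epsilon/(1+\epsilon)+T^mZ$, where $\epsilon$ is $0$ or $T^k$ with $k\geq1$. Expanding $1+Y=(1+\epsilon)/(1-(1+\epsilon)T^mZ)$ gives
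$$Y=\epsilon+(1+\epsilon)^2T^mZ+T^{2m}\,\frac{(1+\epsilon)^3Z^2}{1-(1+\epsilon)T^mZ}.\tag{4.2}$$
We write $\epsilon/(1+\epsilon)=\sum\mu_pT^p$, so that $\mu_p\in\{-1,0,1\}$.

**Lemma 4.2 (Bounded digits).** *Suppose that $y_1\cdots y_i$, $i\geq 0$, is a prefix of a word in $\mathbf 0\mathcal L$. Then $|y_{i+l}|\le C^l$ for all $l\ge1$, where $C$ is a constant. If the prefix has two non-zero entries, the first two being in positions $k<m$, then $i<2m$ and $X\equiv T^k/(1+T^k)\bmod T^m$.*

*Proof.* If the prefix has a non-zero entry, let $k$ be the first such position and put $\epsilon=T^k$. Otherwise put $\epsilon=0$. If there is no second non-zero entry, put $m=i+1$. In all cases $Y\equiv\epsilon \bmod T^m$. Since $X=Y/(1+Y)$, we get $X=\epsilon/(1+\epsilon)+T^mZ$, where the coefficients of $Z$ are at most $2M+2$ in absolute value.

If $m\le i$, then $Z(0)=y_m\ge M$. By (4.2),
$$y_{2m}\ge M^2-4(2M+2)>4M .$$
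So $y_{2m}$ is not part of the prefix. Thus $i<2m$ in all cases.

The first two terms of (4.2) have bounded coefficients. In the last fraction, majorize $1+\epsilon$ by $(1-T)^{-1}$, majorize $Z$ by $(2M+2)(1-T)^{-1}$, and majorize $(1+\epsilon)T^mZ$ by $(2M+2)T(1-T)^{-2}$. The result is a fixed series with positive radius of convergence. So the coefficient of $T^j$ in that fraction is at most $C_1^{j+1}$ in absolute value, for a constant $C_1>1$. Since $i+l-2m\le l-1$, the bound follows. ∎

**Lemma 4.3 (Position of an orbit).** *Let $d=d_1\cdots d_j$, $j\geq1$, be a prefix of a word in $\mathbf 0\mathcal L$. Let $z\in[0,5\beta]$ and $\zeta=P_d^{-1}gP_x(z)$. There is a constant $C'$ such that, for large $\beta$, one of the following holds:*

*(i) $|\zeta|\le C'$, or $\tfrac12\le t^l|\zeta|\le C'$ for some $l\ge1$;*

*(ii) $j\ge n$, $d_p=y_p$ for all $p<n$, and $|t^{j-n}\zeta-z|\le C'$.*

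*Moreover, if $d=y_1\cdots y_n$, then $|\zeta-z|\le1$.*

*Proof.* By Lemma 4.2 with $i=0$, the series $Y(t)$ converges to $g(X(t))$. Since $x$ begins with $\mathbf 0$, we have $X(t)=O(t^4)$ and $n\ge3$. Hence
$$gP_x(z)=Y(t)+\frac{t^nz}{(1-X(t))(1-X(t)-t^nz)}=Y(t)+t^n\big(z+O(t)\big).$$
Let $i$ be the first index with $d_i\ne y_i$, or $\min(j,n)$ if that is smaller or there is no such index. Apply Lemma 4.2 to the prefix $y_1\cdots y_{i-1}$. It gives $|y_i|\le C$ and
$$t^{j-i}\zeta=t^{-i}\big(gP_x(z)-P_d(0)\big)=(y_i-d_i)+t^{n-i}z+O(t).$$
If $i=n$, this is (ii), and it also gives the last assertion. If $i<n$, then $t^{n-i}z=O(1/\beta)$. In that case either $i=j$, or $y_i-d_i$ is a bounded non-zero integer, and we obtain (i). ∎

**Lemma 4.4 (Decoding).** *(a) If $d\in\mathbf 0\mathcal L$ has length $n$ and $d_p=y_p$ for $p<n$, then the letters of $x$ form a string of zeros followed by a history.*

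*(b) If $e\in\mathsf{Halt}$, one can choose $x$ ending in $\hat c_e$ so that $y_1\cdots y_n\in\mathbf 0\mathcal L$.*

*Proof.* (a) The first two non-zero entries of $d$ are in positions $k=3r+1$, with $r\ge1$, and $m\equiv1\bmod3$. Put $u_p=x_p-\mu_p$, and $u_p=0$ for $p\le0$. By Lemma 4.2 and (4.2), we have $u_p=0$ for $p<m$, and
$$d_p=u_p+2u_{p-k}+u_{p-2k}\qquad(m\le p<n).\tag{4.3}$$
These $d_p$ are multiples of $3$, so by induction the $u_p$ with $p<n$ are too.

Write $x_p=\sigma_p+\nu_p$, where $\sigma_p$ is the letter of the block if $p\equiv1\bmod 3$, and $\sigma_p=0$ otherwise. The difference $\nu_p-\mu_p$ is a multiple of $3$ of absolute value at most $2$. Hence $u_p=\sigma_p$ for $p<n$.

Let $(a_l,2b_l,b_l')$ be the block of $d$ starting at $p=m+3(l-1)$. Since $k\equiv1\bmod3$, equation (4.3) at $p$ and at $p+1$ gives
$$a_l=\sigma_p,\qquad b_l=\sigma_{p-3r}=a_{l-r},$$
where $a_l=0$ for $l\le0$. By Lemma 2.2, $a_1\cdots a_L$ is a history.

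(b) Take a history $a_1\cdots a_L$ of width $r$ ending in $c_e$, and put $k=3r+1$. Choose $m>\max(k,3L)$ with $m\equiv1\bmod3$ and $m+3L\equiv0\bmod k$. Put $n=m+3L-1<2m$. Define $x_p=\mu_p+\sigma_p$ for $p\le n$, where $\sigma_{m+3(l-1)}=a_l$ and all other $\sigma_p$ vanish.

The word $x$ begins with $\mathbf 0$. As $n\equiv-1\bmod k$ and $3|c_e|<k$, its last $3|c_e|$ positions contain no multiple of $k$. So it ends in $\hat c_e$. By (4.2), the word $y_1\cdots y_n$ has a $1$ in position $k$, zeros in the other positions before $m$, and then the blocks $(a_l,2a_{l-r},a_{l-2r})$. It therefore lies in $\mathbf 0\mathcal L$. ∎

*Proof of Proposition 4.1.* A path from $s$ to a state has label $P_d^{-1}gP_x$, with $x$ and $d$ as in Lemma 4.3. Part (b) thus follows from Lemma 4.4(b) and the last assertion of Lemma 4.3. For (a), we go through the possible ends of a path that starts in a window.

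*Paths ending at $\mathrm{in}$ or $s$.* A non-empty such path takes the window into $(-1,1)$, so it misses the windows there. By (4.1), a non-empty path ending at $s$ produces points $P_{b'}(z')$, where $b'$ is a source block. Here $z'\in W_s$ if the path is a single loop. Otherwise $|z'|<1$ or $2\beta-1<z'<4\beta+1$.

Suppose that $P_{b'}(z')=P_b(z)$ with $z\in W_s$. Then $z-z'=\sum_{i=1}^3(b_i'-b_i)t^{i-3}$ is an integer, which vanishes only if $b=b'$. Its absolute value is at most $2$ or at least $\beta^2/2$. On the other hand, $|z-z'|<1$ if $z'\in W_s$, and $\beta/2<|z-z'|<5\beta$ otherwise. So $z'\in W_s$ and $b'=b$. This shows that the loops at $s$ are isolated.

*Paths ending at a state.* A path which starts in a window $W_q$ and makes $l\geq0$ transitions ends at points $t^{-3l}(-\beta+O(1))$. A path from $W_s$ or $W_{\rm in}$ is covered by Lemma 4.3 and (4.1). For large $\beta$, neither (i) nor (ii) allows a point of this negative form. So no non-empty path meets a window $W_q$.

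The same observation shows that the image of $W_q$ under a transition can only meet other images under single transitions. The intervals $P_b^{-1}(W_q)$ have radius $t$ and distinct integer centres
$$-(\beta+q)t^{-3}-b_1t^{-2}-b_2t^{-1}-b_3,$$
so the transitions are isolated. The edge $s\to1$ is isolated too. Indeed, it is the only edge entering the state $1$, and no non-empty path meets $W_s$ or $W_1$.

*Paths ending at $\mathrm{out}$.* By the above, a point can reach $W_{\rm out}$ only in case (ii) of Lemma 4.3, with $j=n$, and starting from $W_{\rm in}$. The path then uses an edge $h_e$, and $d\in\mathbf 0\mathcal L$. By Lemma 4.4(a), the letters of $x$ are zeros followed by a history. By (4.1), they end with a non-empty prefix of $c_e00\cdots$. This prefix starts with $q_0\ne0$, so it contains no zero and ends with $\#$. It is therefore $c_e$, and $e\in\mathsf{Halt}$. But $\mathcal D$ has no edge $h_e$ for such $e$. ∎

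### 4.2. Rigidity

**Proposition 4.5 (Rigidity).** *Let $\mathcal D$ be a rational diagram with wandering windows. Let $\mathcal D_0$ be a subdiagram with finitely many edges, all isolated in $\mathcal D$. One can add finitely many vertices and rational edges, shrink the windows at the vertices of $\mathcal D_0$, and choose windows at the new vertices, so that the following hold.*

*(a) The windows of the enlarged diagram are wandering.*

*(b) There is a trap $\mathcal K_1$ between two distinct new vertices with this property. Let $V$ be a neighbourhood of the identity in $G$. Every sufficiently small perturbation of the labels of $\mathcal D_0$ and of the new edges either falls into $\mathcal K_1$, along a path made of these edges, or satisfies*
$$\tilde A_\alpha=g_wA_\alpha g_v^{-1}\quad\text{for all edges }\alpha:v\to w\text{ of }\mathcal D_0,\tag{4.4}$$
*for some $g_v\in V$.*

*Proof.* We mark finitely many points whose incidences determine the labels. We then add a trap which catches any broken incidence.

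**Step 1: marked points.** For each vertex $v$ of $\mathcal D_0$, choose three rational *base points* in $W_v$. Let $X_w$ consist of the base points of $w$, together with the images of the base points of $v$ under all edges $v\to w$ of $\mathcal D_0$. Choose a square integer $R\ge4$ such that every $X_w$ lies in
$$\Xi=\{j/R:\ j\in\mathbb Z,\ |j|\le R^2\}\cup\{\infty\}.$$
Add vertices $r_0$ and $r_1$, and a vertex $v'$ for each vertex $v$ of $\mathcal D_0$. Add identity edges $v'\to v$ and $v'\to r_1$. Add edges $r_0\to r_1$ labelled
$$z\mapsto (z+j)/R\quad(-R^2\le j\le R^2-2)\qquad\text{and}\qquad z\mapsto4z/R .$$
The *entries* are the points of $X_v$ at $v'$, and the points $\infty,0,1,2$ at $r_0$. The *exits* are the points of $X_v$ at $v$, and the points of $\Xi$ at $r_1$.

For $w$ in $\mathcal D_0$, let $N_w\supset X_w$ be the union of $W_w$ and the sets $A_\alpha(W_v)$, over the edges $\alpha:v\to w$ of $\mathcal D_0$. The windows are wandering and these edges are isolated. So a path of $\mathcal D$ taking a point of $N_v$ into $N_w$ is empty or is a single edge of $\mathcal D_0$. For the same reason, no path of $\mathcal D$ leads from $N_v$ to a window outside $\mathcal D_0$, or from such a window to $N_v$.

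Choose points $p_v,p_{v'}\in W_v$ and $p_{r_0},p_{r_1}\in\mathbb R$, all algebraically independent over $\mathbb Q$. As windows at $v,v',r_0,r_1$, take small intervals around them. Take also small neighbourhoods $U_x$ of the entries and $U_y'$ of the exits. At $v$ and $v'$, choose all these neighbourhoods inside $N_v$, and the windows inside $W_v$.

By the previous paragraph, only finitely many paths can connect these neighbourhoods to one another. All labels, entries and exits are rational. So, once the neighbourhoods are small enough:

1. the windows are wandering;
2. no path, even an empty one, takes a point of some $U_x$ into a window, or a point of a window into some $U'_y$;
3. $A_\gamma(U_x)$ meets $U'_y$ for only finitely many triples $(x,\gamma,y)$, and for these $A_\gamma(x)=y$.

We call these triples *connections*.

**Step 2: the trap.** Add a vertex $v_-$ with a loop $z\mapsto z/4$, and a vertex $v_+$ with a loop $z\mapsto4z$. For every entry or exit $x$, fix a rational map $\phi_x$ with $\phi_x(0)=x$. Let $\tau$ be a small power of $1/4$.

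For each entry $x$, add an edge from $v_-$ to its vertex, labelled $z\mapsto\phi_x(\tau z)$. For each exit $y$, add an edge from its vertex to $v_+$, labelled $z\mapsto\tau^{-1}\phi_y^{-1}(z)$. Each connection then gives a path $v_-\to v_+$ with label
$$z\mapsto\frac{\kappa z}{1+cz},\qquad c=O(\tau),\tag{4.5}$$
where $\kappa>0$ does not depend on $\tau$. We prolong this path by loops at its ends so that $1\le\kappa<4$. Below, $\kappa$ ranges over the resulting finite set of values.

Choose $\eta>0$ so small that the intervals $4^j(\kappa-6\eta,\kappa+6\eta)$ are disjoint for distinct pairs $(j,\kappa)$, $j\in\mathbb Z$, and that $\eta<1/100$. Put
$$W_{v_+}=\bigcup_\kappa\big\{z:\ \eta/2<\big||z|-\kappa\big|<6\eta\big\},\qquad W_{v_-}=\big\{z:\ \big||z|-1\big|<\delta\big\}.$$
The closure of $W_{v_+}$ lies in $[-5,5]$ and misses the closed set $\Pi=\{\pm4^j\kappa\}\cup\{0\}$.

We check (a) for small $\delta$ and $\tau$. The loops at $v_\pm$ move the windows there off themselves. A path leaving $v_-$ takes $W_{v_-}$ into some $U_x$, so by property 2 it misses the windows of Step 1. A point which uses the exit edge of $y$ from outside $U_y'$ lands outside $[-5,5]$ and stays there. By properties 2 and 3, the only paths left to consider are connections with loops at their ends. By (4.5), these take $W_{v_-}$ to within relative error $O(\delta+\tau)$ of $\Pi$. So they miss $W_{v_+}$, and (a) holds. We also require $|c|<\eta/200$ in (4.5).

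Let $\mathcal K$ be the compact set of maps
$$z\mapsto\frac{\kappa'z+u}{1+cz},\qquad \eta\le|\kappa'-\kappa|+|u|\le5\eta\ \text{ for some }\kappa,\qquad |c|\le\eta/100 .$$
When $c=0$, the image of $1$ or of $-1$ is at distance exactly $|\kappa'-\kappa|+|u|$ from $\kappa$ or $-\kappa$ respectively. Allowing $c\ne0$ moves these images by less than $\eta/10$. So $\mathcal K$ is a trap from $v_-$ to $v_+$. Let $\mathcal K_1$ be a trap which is a neighbourhood of $\mathcal K$.

**Step 3: connections persist.** Consider a small perturbation which does not fall into $\mathcal K_1$. Its loops at $v_-$ and $v_+$ have the forms $z\mapsto f_-(f_-^{-1}(z)/\lambda_-)$ and $z\mapsto f_+(\lambda_+f_+^{-1}(z))$. Here $f_\pm$ are close to the identity and $\lambda_\pm$ are close to $4$. We may assume that $f_+\mathcal Kf_-^{-1}\subset\mathcal K_1$.

Let $\tilde F$ be the perturbed label of a path (4.5), and write
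$$f_+^{-1}\tilde Ff_-(z)=\frac{\kappa_0z+u_0}{1+c_0z},\qquad|\kappa_0-\kappa|+|u_0|<\eta,\quad|c_0|\le\eta/100 .$$
Adding $n$ loops at each end of the path replaces the coefficients by
$$\kappa_n=(\lambda_+/\lambda_-)^n\kappa_0,\qquad u_n=\lambda_+^nu_0,\qquad c_n=\lambda_-^{-n}c_0 .$$
Put $D_n=|\kappa_n-\kappa|+|u_n|$. If $u_0\ne0$, there is a first $n$ with $D_n\ge\eta$. For this $n$,
$$D_n\le\tfrac92D_{n-1}+5\,|\lambda_+/\lambda_--1|\le5\eta ,$$
and the perturbation falls into $\mathcal K_1$. Hence $u_0=0$, that is, $\tilde F(f_-(0))=f_+(0)$.

For an entry $x$, let $\tilde x$ be the image of $f_-(0)$ under its perturbed edge. For an exit $y$, let $\tilde y$ be the preimage of $f_+(0)$ under its perturbed edge. These points tend to $x$ and $y$ as the perturbation tends to zero. We have shown that
$$\tilde A_\gamma(\tilde x)=\tilde y\quad\text{for every connection }(x,\gamma,y).\tag{4.6}$$

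**Step 4: the labels are determined.** Let $f\in G$ send $\infty,0,1/R$ to the corresponding perturbed exits at $r_1$. It is close to the identity. Let $f(\xi_j)$ be the perturbed exit corresponding to $j/R$.

By (4.6), each of the quadruples $(\infty,\xi_j,\xi_{j+1},\xi_{j+2})$ and $(\infty,\xi_0,\xi_4,\xi_8)$ is a Möbius image of the four perturbed entries at $r_0$. So they all have the same cross-ratio. In other words,
$$\frac{\xi_{j+2}-\xi_{j+1}}{\xi_{j+1}-\xi_j}=\frac{\xi_8-\xi_4}{\xi_4-\xi_0}=\varrho$$
for a number $\varrho>0$ independent of $j$. The first ratio being constant, the second equals $\varrho^4$. Hence $\varrho=1$ and $\xi_j=j/R$ for all $j$. The perturbed exits at $r_1$ are thus the images of the original ones under $f$.

Put $g_v=\tilde A_{v'\to v}\,\tilde A_{v'\to r_1}^{-1}\,f$, which is close to the identity. Apply (4.6) to the two edges leaving $v'$. It shows that, for $x\in X_v$, the perturbed entry at $v'$ is carried to $g_v(x)$, and that this is the perturbed exit at $v$.

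Now let $\alpha:v\to w$ be an edge of $\mathcal D_0$ and let $x$ be a base point of $v$. The path $v'\to v\to w$ through $\alpha$ connects $x$ to $A_\alpha(x)$. So (4.6) gives $\tilde A_\alpha g_v(x)=g_wA_\alpha(x)$. Two Möbius maps which agree at three points are equal, and (4.4) follows. ∎

### 4.3. Proof of the Main Theorem

Fix $\beta$ as in Proposition 4.1, and apply Proposition 4.5 to the diagrams of §4.1. The windows at $\mathrm{in}$ and $\mathrm{out}$ are unchanged. Let $\mathcal K_2$ be a trap from $\mathrm{in}$ to $\mathrm{out}$ which is a neighbourhood of $\mathcal K_0$. Apply Lemma 3.2 with the traps $\mathcal K_1$ and $\mathcal K_2$.

Let $B=(B_1,\dots,B_{N_0-1})$ list the maps $B_\alpha$ for all edges other than the $h_e$, lifted to $\mathrm{SL}(2,\mathbb Q)$. This is a fixed finite list of rational matrices, so algorithms may use it. For every $e\geq0$, put
$$H_e=C_s\,h_e\,C_{\rm in}^{-1},\qquad \mathbf p_e=(B,H_e),$$
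lifting $h_e$ to the matrix with positive diagonal. The sequence $\mathbf p_e$ is computable. The digits of $P_{\hat c_e}(0)$ converge to an eventually periodic sequence, so $\mathbf p_e$ converges to a rational tuple $\mathbf p_\infty$.

Any tuple $(\tilde B,\tilde H)$ defines labels $\tilde A_\alpha=C_w^{-1}\tilde B_\alpha C_v$, and a label $\tilde h=C_s^{-1}\tilde HC_{\rm in}$ for a single edge $\mathrm{in}\to s$. The label of a non-empty closed path is conjugate to a product of the tuple. So Lemma 3.2(b) gives the following.

> $(*)$ If $\tilde B$ is close enough to $B$ and the labelling falls into $\mathcal K_1$ or $\mathcal K_2$, then some product of $(\tilde B,\tilde H)$ has trace of absolute value in $(1,2)$.

**Lemma 4.6 (Non-halting inputs).** *If $e\notin\mathsf{Halt}$, then $\mathbf p_e$ generates a semidiscrete inverse free semigroup, and $\mathbf p_e\in\partial\mathcal E_{N_0}\subset\mathcal E_{N_0}^c$.*

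*Proof.* The map $h_e$ labels an edge of $\mathcal D$. By Lemmas 3.2(a) and 3.1, the semigroup is semidiscrete and inverse free, and $\mathbf p_e\notin\mathcal E_{N_0}$. Now perturb one loop at $s$ so that its trace changes. Then (4.4) fails, so a small such perturbation falls into $\mathcal K_1$. By $(*)$ it is elliptic. ∎

**Lemma 4.7 (Halting inputs).** *There are uniformly r.e. open sets $O_e\ni\mathbf p_e$ with the following property. If $e\in\mathsf{Halt}$, every tuple in $O_e$ has a product whose trace has absolute value in $(1,2)$.*

*Proof.* Choose a neighbourhood $V$ of the identity, defined by strict rational polynomial inequalities, with $VV\mathcal K_0V^{-1}V\subset\mathcal K_2$. Choose a rational ball $U\ni B$ in which $(*)$ holds and Proposition 4.5(b) applies to $V$. Take it so small that the labels of the edges into $\mathrm{out}$ stay in $V$.

Let $\tilde L$ be the perturbed loop at $\mathrm{in}$. Let $\tilde P_e$ be the product of perturbed loops at $s$ corresponding to $P_{\hat c_e}$. Define $O_e$ by the conditions
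$$\tilde B\in U,\qquad \tilde E:=\tilde P_e^{-1}\,\tilde h\,\tilde L^{|c_e|-1}\in V .$$
These are strict polynomial inequalities whose rational coefficients are computable from $e$. So the sets $O_e$ are uniformly r.e. At $\mathbf p_e$ the map $\tilde E$ is the identity, by the remark after (4.1).

Let $e\in\mathsf{Halt}$ and take a tuple in $O_e$. If it falls into $\mathcal K_1$, we conclude by $(*)$. Otherwise (4.4) holds. Follow the loop at $\mathrm{in}$ exactly $|c_e|-1$ times, then the edge to $s$, then the path $\gamma_e$ to an accepting state $q$, and finally the edge to $\mathrm{out}$. The label of this path is
$$\tilde A_{q\to\rm out}\,\tilde A_{\gamma_e}\tilde P_e\tilde E=\tilde A_{q\to\rm out}\;g_q\,\big(A_{\gamma_e}P_{\hat c_e}\big)\,g_s^{-1}\,\tilde E .$$
By Proposition 4.1(b), it belongs to $VV\mathcal K_0V^{-1}V\subset\mathcal K_2$. So $(*)$ applies again. ∎

*Proof of the Main Theorem.* Let $K$ be $\partial\mathcal E_{N_0}$ or $\mathcal E_{N_0}^c$, and let $U'$ be a rational ball containing $\mathbf p_\infty$. For all but finitely many $e$ we have $\mathbf p_e\in U'$. For these $e$, Lemmas 4.6 and 4.7 give
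$$O_e\cap U'\cap K\ne\emptyset\iff e\notin\mathsf{Halt}.$$
If $K$ were lower computable in $U'$, Lemma 2.1(a) would make the complement of $\mathsf{Halt}$ r.e. This is a contradiction.

For $N>N_0$, append $N-N_0$ copies of $B_1$ to each $\mathbf p_e$, and replace $O_e$ by $O_e\times \mathrm{SL}(2,\mathbb R)^{N-N_0}$. Both lemmas remain true, and the same argument applies. ∎

*Proof of Theorem 1.1.* (a) If $e\notin\mathsf{Halt}$, the semigroup generated by $\mathbf p_e$ is semidiscrete, inverse free and without elliptic elements, by Lemma 4.6. If $e\in\mathsf{Halt}$, Lemma 4.7 gives an element with rational trace of absolute value in $(1,2)$. This element is elliptic. It has infinite order, because the trace of an element of finite order is an algebraic integer. So the semigroup is not semidiscrete. A decision procedure for any of the three properties would therefore decide $\mathsf{Halt}$.

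(b) Let $S$ be the semigroup generated by $B$, and put
$$J_e=C_sP_{\hat c_e}\big(\,[\tfrac52\beta,\tfrac72\beta]\,\big).$$
If $e\notin\mathsf{Halt}$, then $P_{\hat c_e}$ is the label of a non-empty path $\mathrm{in}\to s$ in $\mathcal D$. So $J_e\subset\Omega$ by Lemma 3.2(a), and $J_e$ misses $\Lambda^-(S)$ by Lemma 3.1.

If $e\in\mathsf{Halt}$, consider the element of $S$ given by $\gamma_e$ followed by the edge to $\mathrm{out}$. By Proposition 4.1(b), it maps $J_e$ onto an arc containing $C_{\rm out}(W_{\rm out})$. This arc meets $\Lambda^-(S)$ by Lemma 3.2(c). By backward invariance, so does $J_e$.

Thus $J_e\cap\Lambda^-(S)=\emptyset$ exactly when $e\notin\mathsf{Halt}$. By Lemma 2.1(b), the set $\Lambda^-(S)$ is not upper computable. ∎

## References

[ABY] A. Avila, J. Bochi, J.-C. Yoccoz, *Uniformly hyperbolic finite-valued SL(2,ℝ)-cocycles*, Comment. Math. Helv. 85 (2010), 813–884.

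[BY] M. Braverman, M. Yampolsky, *Computability of Julia Sets*, Springer, 2009.

[Ch] A. Christodoulou, *Parameter spaces of locally constant cocycles*, arXiv:2009.14511.

[CRY] D. Coronel, C. Rojas, M. Yampolsky, *Non computable Mandelbrot-like set for a one-parameter complex family*, arXiv:1703.04668.

[Du] S. Dube, *Undecidable problems in fractal geometry*, Complex Systems 7 (1993).

[FMS] D. Fried, S. M. Marotta, R. Stankewitz, *Complex dynamics of Möbius semigroups*, Ergodic Theory Dynam. Systems 32 (2012).

[He] P. Hertling, *Is the Mandelbrot set computable?*, Math. Log. Q. 51 (2005), 5–18.

[JS] M. Jacques, I. Short, *Semigroups of isometries of the hyperbolic plane*, arXiv:1609.00576.

[Ma] A. Markowitz, *Recognition and constructive membership for discrete subgroups of SL₂(ℝ)*, arXiv:2410.18315.

[Pe] R. Penrose, *The Emperor's New Mind*, Oxford University Press, 1989.

[QSDL] T. Quartz, I. O. Shevchenko, H. De Sterck, J. Liu, *Mortality is undecidable for 2×2 integer matrices*, arXiv:2611.06562.

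[We] K. Weihrauch, *Computable Analysis*, Springer, 2000.

[Yo] J.-C. Yoccoz, *Some questions and remarks about SL(2,ℝ) cocycles*, in: Modern Dynamical Systems and Applications, Cambridge University Press, 2004, 447–458.
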